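\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\new}{^{\mathrm{new}}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\avg}{avg}

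\begin{document}

\title{Rank growth of arbitrary elliptic curves over $N$-th root extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $F$, let $n$ be a power of $3$, and put $K_d=F(\sqrt[2n]{d})$. Shnidman and Weiss showed that the new rank of $E$ over $K_d$ is bounded on average when $E$ has a $3$-isogeny. We prove this for every $E$ and every $F$, with a bound linear in $n$ and an exponential tail. When $E$ has no $3$-isogeny, we show that the whole rank of $E(K_d)$ is bounded on average.

The main step is a bound for the average size of the $3$-Selmer group in any quadratic twist family of elliptic curves over any number field. We obtain it by using the Hesse pencil to turn Selmer elements into rational points on two families of conics.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $E$ denotes an elliptic curve over a number field $F$. One would like to know how much the Mordell--Weil group grows when $F$ is replaced by an extension $K$ drawn from a natural family. Mazur and Rubin \cite{MR} found many cyclic extensions in which it does not grow at all, and Smith \cite{Sm} proved that the rank is bounded on average over the cyclic extensions of any fixed prime degree.

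We consider the radical extensions $K_d=F(\sqrt[2n]{d})$, where $n$ is a power of $3$. Following Shnidman and Weiss \cite{SW1}, we remove the contribution of the subfields by setting
\[E(K/F)\new=E(K)\Big/\sum_{F\subset L\subsetneq K}E(L).\]
We order the classes $d\in F^\times/F^{\times 2n}$ by their height $\hgt(d)=\Nm\mathfrak a(d)$. Here $\mathfrak a(d)$ is the integral ideal whose exponent at each prime $v$ is the least non-negative residue of $v(d)$ modulo $2n$.

\subsection{Rank growth}

The main result of \cite{SW1} is that the average of $\rk E(K_d/F)\new$ is bounded, provided that $E$ has a $3$-isogeny over $F$. Our first theorem removes this hypothesis.

\begin{theorem}\label{thm:new}
Let $E$ be any elliptic curve over a number field $F$. There is a constant $C=C(E,F)$ with the following property. For every power $n$ of $3$, as $d$ runs over the elements of $F^\times/F^{\times 2n}$ of order $2n$,
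\[\limsup_{X\to\infty}\ \avg_{\hgt(d)<X}\ 3^{\,\rk E(K_d/F)\new/\varphi(n)}\le C.\]
In particular, the average of $\rk E(K_d/F)\new$ is bounded, with limsup at most $\varphi(n)\log_3C$.
\end{theorem}

Thus the $d$ with new rank at least $r\varphi(n)$ have upper density at most $C3^{-r}$. The isogeny is essential in \cite{SW1}. It reduces the problem to Galois modules of order $3$, whose Selmer elements are counted by binary cubic forms \cite{BKLS,SW2}. The methods of Smith \cite{Sm} and Koymans--Smith \cite{KS} allow larger modules, but need the module to be constant in the family. That fails for $n>1$, as the twists have order divisible by both $2$ and $3$. These methods do apply to the subfields of odd degree, and combining them with our results gives the following.

\begin{theorem}\label{thm:full}
Suppose that $E$ has no $3$-isogeny over $F$, and let $n$ be a power of $3$. As $d$ runs over the elements of $F^\times/F^{\times 2n}$ of order $2n$, ordered by height, the average of $\rk E(K_d)$ is bounded.
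\end{theorem}

We do not determine these averages, and our bounds depend on $E$. We also leave open Theorem \ref{thm:full} for curves with a $3$-isogeny, and both theorems for radical extensions of general degree.

\subsection{The two conics}

The input that replaces binary cubic forms is the following result on the quadratic twists $E_d$ of $E$.

\begin{theorem}\label{thm:sel}
Let $E$ be any elliptic curve over a number field $F$. As $d$ runs over $F^\times/F^{\times2}$, ordered by height, the average of $\#\Sel_3(E_d)$ is bounded.
\end{theorem}

Here is the idea, for $F=\Q$ and $|d|\le X$. A Selmer element gives a twisted Hesse pencil of plane cubics. Minkowski's theorem provides a small point $x$ of the plane. The member of the pencil through $x$ has a parameter $u\in\Z^2$ of size $X^{1/2}$. The polar conics of $x$ form a pencil, whose discriminant is a binary cubic form $g_u$ depending linearly on $u$. Restricting these conics to a small line and taking the discriminant again gives a binary quadratic form $Q$ of size $X^{1/3}$. There are $O(X)$ such forms.

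We recover the Selmer element from $Q$ in two steps. The resultant of $Q$ and $g_u$ is minus a square, so $u$ comes from a point on a conic determined by $Q$. Given $Q$ and $u$, the point $x$ comes from a point on a second conic. Once some local choices are fixed, each conic typically has $O(1)$ points of the relevant size. The delicate part is to show that the number of local choices is a function of $Q$ with bounded mean. Losing a constant factor at every bad prime would cost a power of $\log X$.

Several ingredients are borrowed. Passing a member of the Hesse pencil through a rational point is Mazur's method for visualizing elements of order $3$ \cite{Ma}; see also \cite{Fi}. Counting points on quadratic twists through $2$-coverings of the untwisted curve is in the spirit of Chan's discriminant lowering \cite{Ch}. The link between pencils of conics and square classes in cubic algebras is that of \cite{Bh}. Our bound for points on conics is a variant of one due to Heath-Brown \cite{HB}.

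\subsection{Outline}

Section \ref{sec:reduce} reduces Theorems \ref{thm:new} and \ref{thm:sel} to a count of unramified cohomology classes, Theorem \ref{thm:count}. Section \ref{sec:lemmas} contains two general counting lemmas. In Section \ref{sec:hesse} we attach $u$ and $Q$ to a class, and in Section \ref{sec:conics} we bound the fibres of this construction. We prove Theorem \ref{thm:count} in Section \ref{sec:proof}. Theorem \ref{thm:full} is proved in Section \ref{sec:full}, the only place where the preprint \cite{KS} is used.

\section{Reduction to quadratic twists}\label{sec:reduce}

\subsection{Set-up}

Let $\OO$ be the ring of integers of $F$, and let $k=[F:\Q]$. We normalize the absolute values $|\cdot|_v$ to satisfy the product formula, and extend them to $\bar F_v\supset\bar F$. For a vector or a form, $|\cdot|_v$ is the maximum over its coordinates. If $a$ is a vector over $F$, then $H(a)=\prod_v|a|_v$ is its projective height, and $\|a\|$ is the largest modulus of a conjugate of a coordinate. We write $\omega(\cdot)$ for the number of prime factors. If $r_v>0$, with $r_v=1$ for almost all $v$, we have the standard bound
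\begin{equation}\label{eq:box}
\#\{a\in F:|a|_v\le r_v\text{ for all }v\}\ll 1+\textstyle\prod_v r_v.
\end{equation}

Let $S$ be a finite set of places containing those above $6\infty$ and those of bad reduction, and such that the ring $R$ of $S$-integers is principal. We will enlarge $S$ once, in Section \ref{subsec:hesse}. Put $|a|_S=\prod_{v\in S}|a|_v$. Every square class of $F$ contains a squarefree element of $R$. Let $\mathcal D(X)$ be a set of such representatives for the classes with $|d|_S\le X$.

Let $\cS_d\subset H^1(F,E_d[3])$ be the group of classes that are trivial at the places in $S$ and unramified elsewhere. If $v\notin S$ and $v(d)$ is odd, then inertia acts on $E_d[3]$ through $\pm1$, non-trivially, so $H^1(F_v,E_d[3])=0$.

\begin{theorem}\label{thm:count}
If $S$ is large enough, then $\sum_{d\in\mathcal D(X)}\#\cS_d\ll X$.
\end{theorem}

\subsection{The auxiliary abelian varieties}

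As in \cite{SW1}, we use the tensor construction of \cite{MRS}. For $N\ge1$, let $I_{d,N}=\Z[\zeta_N]\sqrt[N]{d}\subset\bar F$, a $G_F$-stable lattice, and let $B_{d,N}=I_{d,N}\otimes E$.

If $d$ has order $2n$, then it is neither a square nor (for $n>1$) a cube, so $t^{2n}-d$ is irreducible. The permutation representation on its roots is $\bigoplus_{N\mid 2n}I_{d,N}\otimes\Q$. The summands with $N<2n$ come from the proper subfields $F(\sqrt[N]d)$. Hence
\begin{equation}\label{eq:ranks}
\rk E(K_d)=\sum_{N\mid 2n}\rk B_{d,N}(F),\qquad \rk E(K_d/F)\new\le\rk B_{d,2n}(F).
\end{equation}

\begin{proposition}\label{prop:reduce}
Assume Theorem \ref{thm:count}, and let $q\mid n$. For large $X$, the average of $\#\Sel_3(B_{d,2q})^{1/\varphi(q)}$ over the $d\in F^\times/F^{\times2n}$ of order $2n$ and height less than $X$ is bounded in terms of $E$ and $F$ alone.
\end{proposition}

\begin{proof}
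Write $\mathfrak a(d)=\mathfrak a_0\mathfrak b^2$ with $\mathfrak a_0$ squarefree. Let $\Sigma$ consist of $S$ and the primes dividing $\mathfrak a(d)$. Then $\Sel_3(B_{d,2q})\subset H^1(G_{F,\Sigma},I_{d,2q}\otimes E[3])$. Filter $I_{d,2q}/3$ by the powers of the prime of $\Z[\zeta_{2q}]$ above $3$. There are $\varphi(q)$ graded pieces, and each is the quadratic character of $d$ or of $-3d$. So $I_{d,2q}\otimes E[3]$ has $\varphi(q)$ graded pieces, each isomorphic to $E_d[3]$ or $E_{-3d}[3]$.

The local $H^1$ of such a piece has bounded order for $v\in S$. For $v\in\Sigma\setminus S$ it has order at most $81$, and it vanishes unless $v\mid\mathfrak b$. Therefore
\[\#\Sel_3(B_{d,2q})^{1/\varphi(q)}\ll 81^{\omega(\mathfrak b)}(\#\cS_d+\#\cS_{-3d}).\]

The non-empty fibres of $d\mapsto\mathfrak a(d)$ all have the same size, say $c_n$. The square class of $d$ determines $\mathfrak a_0$. By Theorem \ref{thm:count}, the sum of the right side over $\hgt(d)<X$ is thus
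\[\ll c_n\sum_{\mathfrak b}81^{\omega(\mathfrak b)}X/\Nm\mathfrak b^2\ll c_nX.\]
The non-trivial squarefree principal ideals account for $\gg c_nX$ classes of order $2n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:new} and \ref{thm:sel}]
For Theorem \ref{thm:new}, take $q=n$ and use \eqref{eq:ranks} and Jensen's inequality. For Theorem \ref{thm:sel}, take $q=n=1$.
\end{proof}

\section{Two counting lemmas}\label{sec:lemmas}

\begin{lemma}\label{lem:conic}
Let $\langle\ ,\ \rangle$ be a non-degenerate symmetric bilinear form on $F^3$. Let $\mathcal Z$ be a finite set of pairwise non-proportional isotropic vectors. Suppose that $|\langle\xi,\xi'\rangle|_v\le r_v$ for all $\xi,\xi'\in\mathcal Z$ and all $v$, where $r_v=1$ for almost all $v$. Then $\#\mathcal Z\ll_F1+(\prod_vr_v)^{1/2}$.
\end{lemma}

\begin{proof}
Assume that $\#\mathcal Z\ge2$. Then we can identify $F^3$ with the space of binary quadratic forms, so that each $\xi\in\mathcal Z$ is a scalar multiple $a\ell^2$ of the square of a linear form, and $\langle a\ell^2,a'\ell'^2\rangle=caa'\det(\ell,\ell')^2$ for a constant $c\ne0$. In particular, distinct elements pair non-trivially.

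Fix an archimedean place $v$. Rescaling the $\ell$, we get vectors $\ell_\xi\in F_v^2$ with $|\langle\xi,\xi'\rangle|_v=|\det(\ell_\xi,\ell_{\xi'})|_v^2$. For $\xi\ne\xi'$, the product formula puts this number in $[r_v/r,r_v]$, where $r=\prod_wr_w$. Take a pair with the largest determinant as a basis. In this basis all coordinates are at most $1$, and all determinants are at least $r^{-1/2}$. The slope of each $\ell_\xi$, or its inverse, lies in the unit disc of $F_v$, and the points of each kind are $r^{-1/2}$-separated for $|\cdot|_v$. So there are $O(r^{1/2})$ of them.
\end{proof}

The next lemma uses the method of Erd\H os \cite{Er} and Shiu \cite{Sh}; compare \cite{NT,CKPS}. We include a proof, since our weights do not depend only on the value of the form.

\begin{lemma}\label{lem:sieve}
Let $\Phi$ be a non-zero form of degree $e\ge1$ in $r$ variables over $\OO$, and let $C,Z\ge1$. Put $j_v(a)=v(\Phi(a))$ for finite $v$, and $j_v(a)=\log^+(|Z|_v^e/|\Phi(a)|_v)$ for infinite $v$. For infinite $v$, let $w_v=(1+j_v)^C$. For finite $v$, let $w_v$ be a function on $\OO_v^r$ such that $0\le w_v\le(1+j_v)^C$, such that $w_v=1$ where $j_v=0$, and such that $w_v(a)$ depends only on $a$ modulo $v^{j_v(a)+1}$. Then
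\[\sum_{\substack{a\in\OO^r,\ \|a\|\le Z\\ \Phi(a)\ne0}}\ \prod_vw_v(a)\ll_{F,\Phi,C}Z^{kr}\prod_{v\nmid\infty}\max\Big(1,\int_{\OO_v^r}w_v\Big).\]
\end{lemma}

\begin{proof}
We may take $Z$ large. Each term is $O(Z^\varepsilon)$, so we may discard $O(Z^{kr-c})$ terms, for any fixed $c>0$. Cut the region into cubes of side $Z^{1/2}$, and discard those on which some conjugate of $\Phi$ falls below $Z^{e-1/4}$. On each remaining cube, the archimedean weight is constant up to a bounded factor. Its integral over the whole region is $O(Z^{kr})$. It is therefore enough to bound the mean of $\prod_{v\nmid\infty}w_v$ over one cube.

Put $Z_0=Z^{1/100}$ and $z_i=Z_0^{2^{-i}}$. Let $\mathfrak s_i$ be the part of the ideal $(\Phi(a))$ supported on primes of norm at most $z_i$. Let $i\ge0$ be minimal with $\Nm\mathfrak s_i\le Z_0$. The primes of norm greater than $z_i$ contribute at most $e^{C_12^i}$ to the weight, where $C_1=C_1(F,\Phi,C)$. We will use the standard estimate
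\begin{equation}\label{eq:meas}
\operatorname{meas}\{j_v\ge l\}\ll\min(\Nm v^{-1},\Nm v^{-l/e})\qquad(l\ge1).
\end{equation}
Put $C_2=C_1+1$. If $\log z_i<2eC_2$, then a power of size $Z^c$ of one of boundedly many primes divides $\Phi(a)$. By \eqref{eq:meas}, we may discard these $a$.

Otherwise, put $\sigma=C_2/\log z_i\le1/2e$, and suppose first that $i\ge1$. There is a divisor $\mathfrak c$ of $\mathfrak s_{i-1}/\mathfrak s_i$ with $Z_0<\Nm(\mathfrak s_i\mathfrak c)\le Z_0^2$. Fix $\mathfrak s_i$, $\mathfrak c$ and the class of $a$ modulo $\mathfrak s_i^2\mathfrak c$. Points of the cube are equidistributed modulo ideals of norm at most $Z^{1/4}$, with relative error $O(Z^{-1/4})$. So Selberg's upper bound sieve, of level $Z_0^2$, handles the condition that no other prime of norm at most $z_i$ divides $\Phi(a)$, and gives the expected density up to a constant.

Insert the factor $(\Nm(\mathfrak s_i\mathfrak c)/Z_0)^\sigma\ge1$ and sum over all choices. The contribution to the mean is
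\[\ll e^{C_12^i}Z_0^{-\sigma}\prod_{\Nm v\le z_i}\int w_v\Nm v^{\sigma j_v}\prod_{z_i<\Nm v\le z_i^2}\ \sum_{l\ge0}\Nm v^{\sigma l}\operatorname{meas}\{j_v\ge l\}.\]
By \eqref{eq:meas}, the factors of the first product are $\int w_v+O(\sigma\log\Nm v/\Nm v)$, and those of the second are $1+O(1/\Nm v)$. Since $Z_0^{-\sigma}=e^{-C_22^i}$, Mertens' estimates bound the contribution by $O(e^{-2^i}\prod_v\max(1,\int w_v))$. The case $i=0$ is the same, without $\mathfrak c$ and $\sigma$. Now sum over $i$.
\end{proof}

\section{Encoding the classes in $\cS_d$}\label{sec:hesse}

\subsection{The Hesse pencil}\label{subsec:hesse}

We refer to \cite{AD} for the classical geometry used here. Let $f_1(x_1,x_2,x_3)$ be a short Weierstrass cubic for $E$, let $f_2$ be its Hessian, and put $f=(f_1,f_2)$. The pencil $\alpha f_1+\beta f_2$ has nine base points, the points of $E[3]$, where $f_1$ and $f_2$ meet transversally. Its singular members are four triangles.

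The translations by $E[3]$ lift to a group $\cH\subset\mathrm{SL}_3(\bar F)$ of order $27$, which fixes $f$. The matrix $\iota=\mathrm{diag}(-1,1,-1)$ sends $f$ to $-f$. Put $\Gamma=\cH\rtimes\langle\iota\rangle$. In $\mathbb P^2$, a non-trivial translation fixes only the vertices of a triangle. Each of the nine involutions of $\Gamma$ fixes a base point, its $(+1)$-eigenspace, and a line, its $(-1)$-eigenspace. We call this line an \emph{axis}. It contains no base point.

Let $M_x$ be the matrix of second derivatives of $\alpha f_1+\beta f_2$ at $x$. For vectors $y,y'$ in the dual space, put
\[G_x=\det M_x,\qquad P_x(y,y')=y^t\adj(M_x)y'.\]
These are binary forms in $(\alpha,\beta)$, of degrees $3$ and $2$.

After linear changes of $x$ and of $(\alpha,\beta)$ over $\bar F$, the pencil becomes $\alpha U/6+\beta V$, where
\[U=x_1^3+x_2^3+x_3^3,\qquad V=x_1x_2x_3,\]
and where $V=0$ is any prescribed triangle. We call these \emph{Hesse coordinates}. We fix such a system for each triangle, up to the action of $\cH$ and permutations of the $x_i$. Changing coordinates multiplies our covariants by fixed non-zero constants, which we suppress. In Hesse coordinates,
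\[M_x=\begin{pmatrix}\alpha x_1&\beta x_3&\beta x_2\\ \beta x_3&\alpha x_2&\beta x_1\\ \beta x_2&\beta x_1&\alpha x_3\end{pmatrix},\qquad
\begin{aligned}G_x&=V\alpha^3-U\alpha\beta^2+2V\beta^3,\\ P_x(y,y)&=q_0\alpha^2-2q_1\alpha\beta-q_2\beta^2,\end{aligned}\]
where, with sums over cyclic permutations,
\begin{equation}\label{eq:q}
q_0=\sum x_2x_3y_1^2,\qquad q_1=\sum x_1^2y_2y_3,\qquad q_2=\sum(x_1^2y_1^2-2x_1x_2y_1y_2).
\end{equation}
Thus $G_x=g_{f(x)}$, where $g_u=u_1g_1+u_2g_2$ for two coprime binary cubics $g_1,g_2$ over $F$. The quartic form $D(u)=\disc g_u$ is separable. In Hesse coordinates it is $4V(U^3-27V^3)$, so $D(f(x))$ vanishes exactly on the triangles.

The $\cH$-invariant cubics in $y$ also form a pencil defined over $F$, and an $F$-basis of it gives a form $P^*_y(x,x)$ in the same way. Exchanging $x$ and $y$ in \eqref{eq:q} exchanges $q_0$ and $q_1$. Hence $P_y^*(x,x)=\Theta P_x(y,y)$ for a linear automorphism $\Theta$ of the space of binary quadratic forms. It is unique, so it is defined over $F$.

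For a binary quadratic form $Q$, put
\[\Delta_1(Q)=\disc Q,\quad\Delta_2(Q)=\disc\Theta Q,\quad\Delta=\Delta_1\Delta_2,\quad\Res_Q(u)=\Res(Q,g_u).\]
We scale $D$ and the $\Delta_i$ to have coefficients in $\OO$. In Hesse coordinates, up to constants,
\begin{equation}\label{eq:disc}
\Delta_1=q_1^2+q_0q_2,\qquad\Delta_2=q_0^2+q_1q_2,\qquad\disc\Res_Q=\Delta_1\Delta_2^2.
\end{equation}
For the last formula, let $(a:1)$ and $(b:1)$ be the roots of $Q$. Then $\Res_Q$ is $q_0^3$ times the product of $V(a^3+2)-Ua$ and $V(b^3+2)-Ub$. These linear forms have determinant $\pm(a-b)(ab(a+b)-2)$.

We now enlarge $S$ so that $\Gamma$, our changes of coordinates and their inverses are integral and unramified outside $S$, and so that the fixed constants in this section are units outside $S$. \emph{In estimates for $v$-adic absolute values with $v\notin S$, all implied constants equal $1$, and ``small'' means less than $1$.} For example, $|\Res_Q|_v\asymp|Q|_v^3$ for all $v$, because $g_1$ and $g_2$ are coprime.

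\begin{lemma}\label{lem:vanish}
Decompose $x=x_++x_-$ and $y=y_++y_-$ under an involution of $\Gamma$. Along $x_-=y_-=0$, the form $P_x(y,y')$ vanishes for every $y'$, and $P_x(y,y)$ vanishes to order at least two.
\end{lemma}

\begin{proof}
Since $f$ is odd under the involution, the $(+,+)$ and $(-,-)$ blocks of $M_{x_+}$ vanish. Hence $\adj(M_{x_+})y_+=0$. Moreover, $P_x(y,y)$ is even in $(x_-,y_-)$.
\end{proof}

Suppose that $D(f(x))\ne0$, and let $\theta\in\bar F^2$ be a root of $G_x$. Then $\adj M_x(\theta)$ has rank one. The kernels of $M_x$ at the three roots span $\bar F^3$, so $P_x(y,y)\ne0$ for $y\ne0$. Write $f_\lambda=\lambda_1f_1+\lambda_2f_2$. The matrix $\adj M_x(\theta)$ kills $M_x(\theta)x=2\nabla f_\theta(x)$. Hence
\[\gamma(\theta)=\frac{P_x(\nabla f_\lambda(x),\nabla f_\lambda(x))(\theta)}{\det(\theta,\lambda)^2},\qquad\kappa(\theta)=\frac{P_x(y,\nabla f_\lambda(x))(\theta)}{\det(\theta,\lambda)}\]
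do not depend on $\lambda$, and
\begin{equation}\label{eq:kappa}
\kappa(\theta)^2=P_x(y,y)(\theta)\,\gamma(\theta).
\end{equation}
In Hesse coordinates, with $W=\sum x_1^3x_2^3$, formula \eqref{eq:q} gives
\begin{equation}\label{eq:W}
P_x(\nabla V,\nabla V)=W\alpha^2-2UV\alpha\beta+3V^2\beta^2.
\end{equation}
So the value of $\gamma$ at the root $\theta_i=(\alpha_i,\beta_i)$ is
\[\gamma_i=W-e_i,\qquad e_i=2U\tau_i-3\tau_i^2,\]
where the $\tau_i=V\beta_i/\alpha_i$ are the roots of $2\tau^3-U\tau^2+V^3$. The $e_i$ are the values of $W$ at which $\prod(t-x_j^3)=t^3-Ut^2+Wt-V^3$ has a double root. Taking discriminants, we find
\begin{equation}\label{eq:e}
\gamma_1\gamma_2\gamma_3=-\tfrac14J^2,\qquad\prod_{i<j}(e_i-e_j)^2=\tfrac1{16}V^3(U^3-27V^3)^3.
\end{equation}
Here $J=\prod_{i<j}(x_i^3-x_j^3)$ is the product of the axes. It is $\Gamma$-invariant, and up to a constant it is defined over $F$. Finally, as $V/U\to0$, we can number the roots so that
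\begin{equation}\label{eq:cusp}
\beta_{1,2}/\alpha_{1,2}\sim\pm(V/U)^{1/2},\qquad e_{1,2}\sim\pm2U^2(V/U)^{3/2},\qquad e_3\sim U^2/4.
\end{equation}

\subsection{A small point}

Let $d\in\mathcal D(X)$. We call $c\in\cS_d$ \emph{generic} if it does not come from the cohomology of a proper submodule of $E_d[3]$. Fix a generic pair $(d,c)$.

Twisting $\cH$ by $d$, through conjugation by $\iota$, gives a central extension $\cH_d$ of $E_d[3]$ by $\mu_3$. The obstruction to lifting $c$ to $H^1(F,\cH_d)$ lies in $\mathrm{Br}(F)$. It vanishes at $v\in S$ and at $v\mid d$, where $c$ is trivial. It vanishes at the other places, where it is inflated from $\widehat\Z$. So $c$ lifts.

For $v\notin S$, the restriction of the lift to inertia comes from $\mu_3$. Since $R$ is principal, we can make all these restrictions trivial by multiplying by a Kummer class. Multiplying the resulting cocycle by $\iota$ on the elements that move $\sqrt d$, we get a cocycle $\psi\colon G_F\to\Gamma$. For $v\notin S$, it is trivial on inertia if $v\nmid d$. If $v\mid d$, it maps inertia onto the group generated by an involution $\iota_v$.

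Let $\cV$ be the three-dimensional $F$-space of $x\in\bar F^3$ fixed by the twisted action $x\mapsto\psi(\sigma)\sigma(x)$. Define the dual space $\cV^*$ similarly. The determinant is $F$-valued on $\cV$, and we use it to measure volumes. Also $f(\cV)\subset\sqrt dF^2$.

The vectors of $\cV$ that are integral outside $S$ form an $R$-lattice. Over $\OO_v^{\ur}$, it is the standard lattice if $v\nmid d$. If $v\mid d$, it is obtained from the standard lattice by multiplying the $(-1)$-eigenspace of $\iota_v$ by $\sqrt d$. So it has covolume $\asymp|d|_S$. For $v\in S$, there are only finitely many cocycles $G_{F_v}\to\Gamma$, hence finitely many possibilities for $\cV\otimes F_v\subset\bar F_v^3$. Minkowski's theorem therefore gives a primitive vector $x$ of the lattice with
\[|x|_S\ll|d|_S^{1/3}.\]

\begin{lemma}\label{lem:generic}
The point $x$ lies on no triangle and on no axis. The point $(U:V:W)\in\mathbb P(1,1,2)$ determines $d$ and $\pm c$.
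\end{lemma}

\begin{proof}
Under the twisted action, the base points form the torsor of $c$, and so do the axes. As $c\ne0$, the point $x$ is not a base point and does not lie on exactly one axis.

Suppose that $x$ lies on a triangle. This triangle is unique, so the group of translations preserving each of its sides is a submodule of order $3$. The twisted action fixes either the only side containing $x$ or the only side not containing it. So $c$ dies in the quotient by this submodule, and is not generic. Since two axes meet in a vertex, the first claim follows.

In particular, $[x]\in\mathbb P^2$ has trivial stabilizer in $\Gamma/\mu_3$, so it determines $\psi$ modulo $\mu_3$. The point $(U:V:W)$ determines the $\Gamma$-orbit of $[x]$, hence the class of $\psi$ in $H^1(F,E[3]\rtimes\{\pm1\})$.
\end{proof}

Put $\epsilon_v=|f(x)|_v/|x|_v^3\ll1$. We call $v$ \emph{close} if $\epsilon_v$ is small. For $v\in S$, this means less than a sufficiently small fixed constant. At a close place, $x$ is near a unique base point, which is fixed by the twisted action of $G_{F_v}$. Let $\iota_v$ be its involution. The eigenspaces of $\iota_v$ in $\cV\otimes F_v$ are rational, and transversality gives $|x_-|_v\asymp\epsilon_v|x|_v$.

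For $v\notin S$ there are two possibilities.
\begin{itemize}
\item $|x|_v=1$. If $v\mid d$, then $v$ is close, and the two meanings of $\iota_v$ agree.
\item $v\mid d$, and $x/\sqrt d$ is a primitive vector whose reduction lies on the axis of $\iota_v$. Then $\epsilon_v=1$. We call such a place \emph{axial}.
\end{itemize}
Choose $m\in R$ with $v(m)=v(f(x)/\sqrt d)$ in the first case and $v(m)=0$ in the second. Put
\[\fm=mR,\qquad\mu=m\sqrt d,\qquad u=f(x)/\mu\in R^2.\]
Thus $v(u)=1$ at the axial places, and $v(u)=0$ at the other places outside $S$. Let $T$ be the power of $2$ with $T\le|u|_S<2T$, and put
\[Y=X^{1/2}/(T\Nm\fm).\]
Since $\prod_{v\in S}\epsilon_v=|u|_S|\mu|_S/|x|_S^3\gg1/Y$, we have
\begin{equation}\label{eq:Y}
Y\gg1,\qquad\epsilon_v\gg1/Y\quad(v\in S).
\end{equation}

Let $T_v=|T|_v^{1/k}$ for infinite $v$, and $T_v=1$ for finite $v$. Changing $m$ by a unit, we take $u$ to be a fixed representative of its class modulo $R^\times$, with $|u|_v\asymp T_v$ for $v\in S$. Replacing $(x,m)$ by $(ax,a^3m)$ with $a\in R^\times$, we also arrange that $|\mu|_v\asymp|\mu|_S^{1/\#S}$ for $v\in S$.

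\subsection{A small line}

Consider the lattice of $y\in\cV^*$ that are integral outside $S$ and satisfy $|y_-|_v\le|\mu|_v$ for all $v\notin S$ dividing $dm$. It has covolume $\asymp|\mu|_S^2$. By Minkowski's theorem, it contains a vector $y\ne0$ such that, for $v\in S$,
\[|y|_v\ll(|\mu|_v/\epsilon_v)^{2/3},\qquad|y_-|_v\ll\epsilon_v(|\mu|_v/\epsilon_v)^{2/3}\ \text{ if $v$ is close}.\]
Define
\[Q=P_x(y,y)/\mu^2.\]
This is a non-zero binary quadratic form over $F$. By Lemma \ref{lem:vanish}, it is integral outside $S$, and $|Q|_v\ll|u|_v^{2/3}$ for $v\in S$. Choosing the representatives $u$ small enough at the finite places of $S$, we may assume that $u$ and $Q$ have coefficients in $\OO$. At any place that is not close, the construction gives
\begin{equation}\label{eq:notclose}
Q=\nu P_{x_0}(y_0,y_0),\qquad|x_0|_v=1,\quad|y_0|_v\le1,\quad|\nu|_v\asymp T_v^{2/3},
\end{equation}
where $x_0$ and $y_0$ are multiples of $x$ and $y$.

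\begin{lemma}\label{lem:local}
The number $-\Res_Q(u)$ is a square in $F$. Moreover, for $v\notin S$:
\begin{enumerate}
\item If $v(\Delta_1(Q))=1$, then $-Q$ is a square modulo $v$. If $v(\Delta_2(Q))=1$, then $-\Theta Q$ is a square modulo $v$.
\item If $v\nmid\Delta_1(Q)$, and $\vartheta\in(\OO_v^{\ur})^2$ is a primitive root of $Q$, then $v(g_u(\vartheta))$ is even or infinite.
\item If $v$ is axial, then $v\mid\Delta_2(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find symmetric matrices $A,B$ over $\OO_v$ and a vector $y'\in\OO_v^3$ with
\begin{equation}\label{eq:model}
g_u=\det(\alpha A+\beta B),\qquad Q=y'^t\adj(\alpha A+\beta B)y'.
\end{equation}
In $\cV\otimes F_v$, take the lattice defined by $|z_+|_v\le1$ and $|z_-|_v\le|\mu|_v^{-1}$ if $v\mid dm$, and the lattice of integral vectors otherwise. Let the columns of $h$ be a basis, with $\det h=\mu^{-2}$. Put $\alpha A+\beta B=\mu h^tM_xh$ and $y'=h^ty$. These are defined over $F_v$ and satisfy \eqref{eq:model}, and $y'$ is integral. Since $f$ is odd, the trilinear form $z^tM_xz'$ only involves terms with one or three minus components. As $|x_-|_v\le|\mu|_v$, each such term is at most $|\mu|_v^{-1}$. So $A$ and $B$ are integral. Exchanging $x$ and $y$, we see that $\Theta Q$ has a representation of the same kind.

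Whenever \eqref{eq:model} holds with $A$ invertible, we have
\[-\Res(Q,g_u)=\big(\det(A)^2\det(y',BA^{-1}y',(BA^{-1})^2y')\big)^2.\]
By covariance it suffices to check this when $A=1$ and $B$ is diagonal, where it is Vandermonde's identity. So the left side is the square of a polynomial in $A,B,y'$. Thus $-\Res_Q(u)$ is a square in $F_v$ for all $v\notin S$, and hence in $F$.

For (2) and the first part of (1), the form $Q$ is primitive. So we may take $y'=(0,0,1)$, and then $Q=\det M'$, where $M'=\alpha A'+\beta B'$ is the upper left $2\times2$ block.

In (1), change variables so that $Q\equiv a\alpha^2$. Then $B'\not\equiv0$, as otherwise $v^2\mid\Delta_1(Q)$. So we may take $B'\equiv\mathrm{diag}(0,b)$ with $b$ a unit. This forces $A'_{11}\equiv0$, whence $a\equiv-A_{12}'^2$. The same argument applies to $\Theta Q$.

In (2), the matrix $M'(\vartheta)$ is singular. It is non-zero modulo $v$, because $\vartheta$ is a simple root modulo $v$. So $\adj M'(\vartheta)$, as a quadratic form, is a unit times the square of a linear form. Expanding the determinant shows that $-g_u(\vartheta)$ is a value of this form.

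In (3), we may assume in Hesse coordinates that $x/\sqrt d\equiv(a,a,b)$ and $y\equiv(t,-t,0)$. Then $(q_0,q_1,q_2)\equiv t^2(2ab,-b^2,4a^2)$, so $q_0^2+q_1q_2\equiv0$.
\end{proof}

\section{Counting points on the two conics}\label{sec:conics}

For each generic pair $(d,c)$ with $d\in\mathcal D(X)$, we fix one choice of the data of Section \ref{sec:hesse}. In this section $T$ is fixed. For finite $v$, put $j_v(u)=v(D(u))$ and $j_v(Q)=v(\Delta(Q))$. For infinite $v$, put
\[j_v(u)=\log^+(T_v^4/|D(u)|_v),\qquad j_v(Q)=\log^+(T_v^{8/3}/|\Delta(Q)|_v).\]
Let $C$ be a large constant. For $a=u$ or $a=Q$, define
\[w^\sharp(a)=\prod_{v\in S\text{ or }j_v(a)\ge2}(1+j_v(a))^C.\]
Let $w^\flat(Q)$ be the product, over the $v\notin S$ with $j_v(Q)=1$, of a factor equal to $2$ if the conclusion of Lemma \ref{lem:local}(1) holds at $v$, and equal to $0$ otherwise. Let $\mathrm{ax}(u,Q)$ be the number of $v\notin S$ with $v(u)=j_v(Q)=1$.

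Below, to \emph{sort by the size} of a quantity means to sort by its valuation if $v$ is finite, and by its dyadic range if $v$ is infinite. The valuations that occur have bounded denominators.

\subsection{The first conic}

\begin{proposition}\label{prop:first}
Fix $Q$ with $\Delta(Q)\ne0$. Summing over the $u$ that occur together with $Q$, we have
\[\sum_u2^{\mathrm{ax}(u,Q)}\ll w^\flat(Q)\,w^\sharp(Q)\,T/H(Q)^{3/2}.\]
\end{proposition}

\begin{proof}
We may assume that some $u$ occurs, so that $w^\flat(Q)\ne0$ and $H(Q)\ll T^{2/3}$. By Lemma \ref{lem:local}, each $u$ gives a zero $(u,z)\in F^3$ of the non-degenerate form $z^2+\Res_Q(u)$. Let $\langle\ ,\ \rangle$ be the associated bilinear form.

Fix $v$, and complete the square: $-\Res_Q=\ell^2+b\ell_0^2$. By \eqref{eq:disc}, we can do this with $|\ell|_v\asymp|Q|_v^{3/2}$, $|\ell_0|_v\asymp1$ and $|b|_v\asymp\varrho_v|Q|_v^3$, where $\varrho_v=|\Delta_1\Delta_2^2|_v/|Q|_v^6$. Put $z_\pm=z\pm\ell(u)$ and $A_v=T_v|Q|_v^{3/2}$. The form is $z_+z_--b\ell_0^2$, and on our zeros
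\[|z_\pm|_v\ll A_v,\qquad|z_+z_-|_v\ll\varrho_vA_v^2.\]
Sort by the size $s$ of $\max(|z_+|_v,\varrho_vA_v)$. Within a part, $|z_+|_v\ll s$ and $|z_-|_v\ll\varrho_vA_v^2/s$. Hence all pairings within a part satisfy
\begin{equation}\label{eq:pair1}
|\langle\ ,\ \rangle|_v\ll\varrho_vA_v^2.
\end{equation}
There are $O(1+j_v(Q))$ parts, and only one if $v\notin S$ and $j_v(Q)=0$. If $v\notin S$ and $j_v(Q)\ge2$, we also sort by $v(u)\in\{0,1\}$.

If $v\notin S$ and $j_v(Q)=1$, we use instead the two sets defined by $b\mid z_+$ and by $b\mid z_-$. On each of them \eqref{eq:pair1} holds. We claim that they cover all $u$, and that $u$ lies in both if $v$ is axial.

If $v\mid\Delta_1$, then $v(b)=1$ and $\ell$ is unramified, so the sets cover; and $v$ is not axial, by Lemma \ref{lem:local}(3). If $v\mid\Delta_2$, then $v(b)=2$. The two linear factors $\ell\pm\sqrt{-b}\,\ell_0$ of $\Res_Q$ are unit multiples of the forms $g_u(\vartheta)$, so their values have even valuation by Lemma \ref{lem:local}(2). If $\ell(u)$ is a unit, then one of $z_\pm$ is a unit and $b$ divides the other. Otherwise both factors have valuation at least $2$, so $b$ divides $\ell(u)$ and $z$. This includes the axial case, and proves the claim.

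Choose a part at every place and intersect. This gives $O(w^\flat(Q)w^\sharp(Q))$ sets, and each $u$ lies in at least $2^{\mathrm{ax}(u,Q)}$ of them.

Proportional vectors $u$ in one set are equal. By our normalization, it suffices to check that they have the same valuation at each $v\notin S$. For $j_v(Q)\ge2$ this is part of the sorting. For $v\nmid\Delta_2$ it follows from Lemma \ref{lem:local}(3). In the remaining case it follows from Lemma \ref{lem:local}(2), since the two forms $g_u(\vartheta)$ are independent.

By the product formula, $\prod_v\varrho_vA_v^2=T^2/H(Q)^3\gg1$. Lemma \ref{lem:conic} finishes the proof.
\end{proof}

\subsection{The second conic}

Let $L$ be the \'etale cubic $F$-algebra defined by $g_u$. Since $\gamma(\theta)$ is a $\Gamma$-invariant function of $x$, the numbers $\gamma_1,\gamma_2,\gamma_3$ are the conjugates of an element $\gamma\in L$. It is invertible, by \eqref{eq:e} and Lemma \ref{lem:generic}.

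\begin{proposition}\label{prop:second}
Fix $\fm$ and $u$.
\begin{enumerate}
\item The number of generic pairs $(d,c)$ giving $\fm$, $u$ and a given class of $\gamma$ in $L^\times/L^{\times2}$ is $\ll4^{\omega(\fm)}Y^{3/2}w^\sharp(u)$.
\item Suppose that $g_u$ is irreducible and $\Delta(Q)\ne0$. The number of generic pairs giving $\fm$, $u$ and $Q$ is $\ll4^{\omega(\fm)}Y^{3/2}\,2^{\mathrm{ax}(u,Q)}w^\sharp(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\gamma=\gamma^0\xi^2$, with $\gamma^0\in L^\times$ fixed and $\xi\in L$. In (2), we fix a root $\theta\in L^2$ of $g_u$ and use \eqref{eq:kappa} to make the specific choice
\begin{equation}\label{eq:xi}
\gamma^0=1/Q(\theta),\qquad\xi=\kappa(\theta)/\mu.
\end{equation}
This $\xi$ lies in $L$, since $\kappa$ is fixed by $\cH$ and negated by $\iota$. Fix square roots of the conjugates of $\gamma^0$, and put $\eta_i=\sqrt{\gamma_i^0}\,\xi_i$. Thus $\eta_i^2=\gamma_i$.

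In any Hesse coordinates, $\hat e_i=e_i/\mu^2$ depends only on $u$. Hence so does the element $\delta\in L$ with conjugates
\[\delta_i=\mu^{-4}\prod_{j\ne i}(\gamma_i-\gamma_j)=\prod_{j\ne i}(\hat e_i-\hat e_j).\]
Consider the non-degenerate form on $L$ given by
\[\langle\xi,\xi'\rangle=\mathrm{Tr}_{L/F}(\gamma^0\xi\xi'/\delta)=\sum_i\eta_i\eta_i'/\delta_i.\]
Each $\xi$ is isotropic, by Lagrange's identity $\sum\gamma_i/\delta_i=0$. If two of the $\xi$ are proportional, then the triples $(W/\mu^2-\hat e_i)_i$ are proportional, hence equal. By Lemma \ref{lem:generic}, at most two pairs $(d,c)$ give the same line $F\xi$. We keep one pair for each line.

We will sort the $\xi$ at each place so that, within a part,
\begin{equation}\label{eq:pair2}
|\langle\xi,\xi'\rangle|_v\le|m|_v^4\quad(v\notin S),\qquad|\langle\xi,\xi'\rangle|_v\ll|\mu\mu'|_v/|u|_v^2\quad(v\in S).
\end{equation}
Primes denote the data attached to $\xi'$, and we drop the subscript on $|\cdot|_v$. For $v\in S$, we first sort by whether $v$ is close.

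\smallskip
\emph{Step 1: the places dividing $\fm$, and the close places in $S$.} Since $W$ does not vanish at the base points, $|W|\asymp|x|^6$. Thus $|\mu^2/W|\asymp\epsilon_v^2/|u|^2$, while $|\hat e_i|\ll|u|^2$. So
\[\eta_i=\pm\sqrt W\,(1-\mu^2\hat e_i/W)^{1/2},\]
where the last root is given by the binomial series. Sort by the signs, up to a common sign, in four ways. If $v\in S$, sort also by the size of $\epsilon_v$, in $O(1+\log^+Y)$ ways by \eqref{eq:Y}.

Within a part, $\langle\xi,\xi'\rangle$ is the second divided difference at $\hat e_1,\hat e_2,\hat e_3$ of the power series
\[\sqrt{W}\sqrt{W'}\,(1-\mu^2t/W)^{1/2}(1-\mu'^2t/W')^{1/2}.\]
The constant and linear terms do not contribute. For $v\mid\fm$, this gives the bound $|m|^4$. For $v\in S$, it gives $O(|x|^3|x'|^3\epsilon_v^4/|u|^4)=O(\epsilon_v^2|\mu\mu'|/|u|^2)$. So \eqref{eq:pair2} holds.

\smallskip
\emph{Step 2: the other places.} Here we aim for
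\begin{equation}\label{eq:pair3}
|\langle\xi,\xi'\rangle|\ll|x|^3|x'|^3/|u|^4,
\end{equation}
which is \eqref{eq:pair2} unless $v$ is axial. We always have $|\eta_i|\ll|x|^3$. If $|D(u)|/|u|^4$ is not small, then $|\delta_i|\asymp|u|^4$ by \eqref{eq:e}, and no sorting is needed.

Otherwise, choose Hesse coordinates in which $\varrho=|V/U|\asymp|D(u)|/|u|^4$ is small. The choice depends only on $u$. By \eqref{eq:cusp}, we have $|\hat e_1-\hat e_2|\asymp\varrho^{3/2}|u|^2$, and the other two differences have size $|u|^2$. So \eqref{eq:pair3} follows from
\begin{equation}\label{eq:pair4}
|\eta_1\eta_1'-\eta_2\eta_2'|\ll\varrho^{3/2}|x|^3|x'|^3.
\end{equation}

For this estimate we may permute the coordinates and rescale, so that $x=(1,s,t)$ with $|t|\le|s|\le1$. Then $|st|=\varrho|U|$, and $|U|\asymp1$ if $s$ is small. Hence $\varrho^{1/2}\ll|s|\le1$. By \eqref{eq:cusp},
\[\gamma_1,\gamma_2=s^3+O(|st|^{3/2}),\qquad|\gamma_1-\gamma_2|\asymp\varrho^{3/2}|U|^2.\]
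It follows that $\max(|\gamma_1|,|\gamma_2|)\asymp|s|^3$: use the first estimate if $t/s$ is small, and the second otherwise. Factoring $\gamma_1-\gamma_2=(\eta_1-\eta_2)(\eta_1+\eta_2)$, we find a sign such that
\begin{equation}\label{eq:sign}
|\eta_1|,|\eta_2|\ll|s|^{3/2},\qquad|\eta_1\mp\eta_2|\ll(\varrho/|s|)^{3/2}.
\end{equation}
Sort by this sign and by the size of $s$. Then \eqref{eq:pair4} holds, because
\[\eta_1\eta_1'-\eta_2\eta_2'=(\eta_1\mp\eta_2)\eta_1'\pm\eta_2(\eta_1'\mp\eta_2').\]
When $v\notin S$, both signs work if $|t|=|s|$, and we do not sort by sign. If $|t|<|s|$, the sign is the residue of $\eta_1/\eta_2$.

\smallskip
\emph{Step 3: the number of parts in case (1).} Step 2 gives $O(1+j_v(u))$ parts. Suppose that $v\notin S$ and $j_v(u)=1$, so that $v$ is not axial. If $|s|<1$, then $v$ is not close, so $v\nmid d$. Then $v(s)$ and $v(t)$ are positive integers with sum $1$, which is absurd. So $|s|=1$, and $\eta_1,\eta_2$ are units. Inertia exchanges the first two embeddings of $L$, so the conjugates $\eta_1\eta_1'$ and $\eta_2\eta_2'$ of $\gamma^0\xi\xi'$ have the same residue. Hence all signs agree, and there is only one part.

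\smallskip
\emph{Step 4: the number of parts in case (2).} We must now bound this number in terms of $Q$. Let $q_0,q_1,q_2$ be the coefficients of $Q$ in our Hesse coordinates, divided by a scalar of size $T_v^{2/3}$. Put $r=\max(|q_0|,|q_1|)$. By \eqref{eq:disc}, $|\Delta(Q)|\ll r^2T_v^{8/3}$.

If $s$ is small, then $v$ is not close. By \eqref{eq:notclose} and \eqref{eq:q}, up to a common factor of size $1$,
\[q_0=sty_1^2+ty_2^2+sy_3^2,\qquad q_1=y_2y_3+s^2y_1y_3+t^2y_1y_2,\qquad|y_i|\le1.\]
Either $|s|\gg r$, or else $|y_2y_3|\asymp r$ and so $|y_3|\gg r$. In the latter case, either $|t|\gg r^2|s|$ or $|q_0|\asymp|sy_3^2|$. So one of the following holds:
\[r\ll|s|\le1,\qquad\varrho^{1/2}\ll|s|\ll\varrho^{1/2}/r,\qquad|q_0|\ll|s|\ll|q_0|/r^2.\]
This leaves $O(1+j_v(Q))$ parts.

Suppose that $v\notin S$ and $j_v(Q)\le1$, so that $r=1$. We show that there is only one part. Let $\Psi=P_x(y,\nabla V(x))$, with $x=(1,s,t)$, and divide $\Psi$ by $\mu$ if $v$ is close. It is an integral binary quadratic form, by Lemma \ref{lem:vanish}. Write the first two roots of $g_u$ as $(1,\beta_1)$ and $(1,\beta_2)$, so that $|\beta_i|=\varrho^{1/2}$. We claim that
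\begin{equation}\label{eq:claim}
|s|=\max(|q_0|,\varrho^{1/2}),\qquad\text{and}\qquad\Psi(1,\beta_1)/\Psi(1,\beta_2)\equiv1\ \text{ if }|t|<|s|.
\end{equation}

If $|s|<1$, then $y_2$ and $y_3$ are units, and the first assertion follows from the formula for $q_0$. Since $\nabla V=(st,t,s)$, all coefficients of $\Psi$ are at most $|s|$. The coefficient of $\alpha^2$ is $s^2t^2y_1+t^2y_2+s^2y_3$. When $|t|<|s|$, it has absolute value $|s|^2>|s|\varrho^{1/2}$. This gives the second assertion.

If $|s|=1$, then $t\equiv0$, and the primitive multiple $G_x/U$ of $g_u$ reduces to $-\alpha\beta^2$. By \eqref{eq:kappa}, \eqref{eq:W} and Gauss's lemma, the reduction of $\Psi^2$ is congruent modulo $\beta^2$ to a unit times $\alpha^2Q$. If $q_0\equiv0$, then $\beta$ divides the reduction of $\Psi$, so $q_1\equiv0$, contrary to $r=1$. Hence $q_0$ and $\Psi(1,0)$ are units, and \eqref{eq:claim} follows.

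So $|s|$ is determined by $u$ and $Q$. By \eqref{eq:xi}, the ratio $\eta_1/\eta_2$ is $\Psi(1,\beta_1)/\Psi(1,\beta_2)$ times a fixed square root of $Q(1,\beta_2)/Q(1,\beta_1)$. Hence the sign in \eqref{eq:sign} is determined too.

\smallskip
\emph{Step 5: the axial places.} These are determined by $u$. Let $\varpi$ be a uniformizer at such a place. By \eqref{eq:pair3}, the form $\varpi\langle\ ,\ \rangle$ is integral on the $\OO_v$-span of a part. The norm of $\delta$ is $-\disc L$ modulo squares. So the discriminant of $\langle\ ,\ \rangle$ is $-\gamma_1\gamma_2\gamma_3$ modulo squares, which has even valuation by \eqref{eq:e}.

If the span has rank three, then $\varpi\langle\ ,\ \rangle$ is therefore degenerate modulo $v$. Its zeros modulo $v$ lie in at most two totally isotropic subspaces, and we divide the part in two accordingly. If the span has smaller rank, then the part has at most two elements, and we separate them. In both cases \eqref{eq:pair2} holds.

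This costs a factor of $2$ at each axial place. In (1), it is absorbed by $w^\sharp(u)$, as $j_v(u)\ge4$. In (2), it is absorbed by $2^{\mathrm{ax}(u,Q)}w^\sharp(Q)$, as $j_v(Q)\ge1$ by Lemma \ref{lem:local}(3).

\smallskip
Finally, $|\mu|_v\ll(X^{1/2}\Nm\fm)^{1/\#S}$ for $v\in S$. So \eqref{eq:pair2} gives uniform bounds with product $\ll\Nm\fm^{-4}\cdot X\Nm\fm^2/T^2=Y^2$. By Lemma \ref{lem:conic}, each choice of a part at every place leaves $O(Y)$ elements. Since $Y(1+\log^+Y)^{\#S}\ll Y^{3/2}$, both bounds follow.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:proof}

\begin{lemma}\label{lem:means}
Summing over the $u$ and $Q$ that occur with a given $T$, we have
\[\sum_uw^\sharp(u)\ll T^2,\qquad\sum_{Q:\ \Delta(Q)\ne0}w^\flat(Q)\,w^\sharp(Q)^2\,T/H(Q)^{3/2}\ll T^2.\]
\end{lemma}

\begin{proof}
The forms $D$ and $\Delta$ are squarefree, so $j_v\ge2$ on a set of measure $O(\Nm v^{-2})$. Where $j_v(Q)=1$, multiplying $Q$ by a non-square unit exchanges the values $2$ and $0$ of the local factor of $w^\flat$. With \eqref{eq:meas}, this shows that the local factors of $w^\sharp(u)$ and of $w(Q)=w^\flat(Q)w^\sharp(Q)^2$ have mean $1+O(\Nm v^{-2})$. The first bound now follows from Lemma \ref{lem:sieve}.

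For the second, restrict $H(Q)$ to a dyadic range $[H,2H)$, and put $K=T^{2/3}/H\gg1$. Write $Q=aQ_0$, where $Q_0\in\OO^3$ is primitive over $R$. We may take $|Q_0|_v\asymp|H|_v^{1/k}$ for infinite $v$, and $|Q_0|_v\asymp1$ for finite $v\in S$. By \eqref{eq:box}, there are $O(K)$ possibilities for $a\in R$.

Fix $a$. At $v\notin S$ with $v\nmid a$, the local factor of $Q_0\mapsto w(aQ_0)$ still has mean $1+O(\Nm v^{-2})$. At the other places, we replace it by $(1+j_v(Q_0))^{2C}$, with $j_v$ as in Lemma \ref{lem:sieve} for $Z\asymp H^{1/k}$. By the divisor bound, this costs a factor $O(K^\varepsilon)$ in total, and the new finite factors have mean $1+O(1/\Nm v)$. Lemma \ref{lem:sieve} gives $\sum_{Q_0}w(aQ_0)\ll K^{2\varepsilon}H^3$.

So the dyadic range contributes $\ll K^{5/2+2\varepsilon}H^3=T^2K^{-1/2+2\varepsilon}$. Summing over $H$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:dyadic}
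The number of generic pairs $(d,c)$ giving $\fm$ and $T$ is $\ll4^{\omega(\fm)}Y^{3/2}T^2$.
\end{proposition}

\begin{proof}
There are four cases. Note that $w^\sharp(u)\ll T^\varepsilon$. Also, if $g_u$ is irreducible, then $\Res_Q(u)\ne0$, and $\gamma\in Q(\theta)L^{\times2}$ by \eqref{eq:kappa}.

\smallskip
\emph{Case 1: $g_u$ is irreducible and $\Delta(Q)\ne0$.} Combine Proposition \ref{prop:second}(2), Proposition \ref{prop:first} and Lemma \ref{lem:means}.

\smallskip
\emph{Case 2: $g_u$ is irreducible and $\Delta_1(Q)=0$.} Then $Q=a\ell^2$ for a linear form $\ell$. As $-\Res_Q(u)$ is a non-zero square, so is $-a$. Hence $\gamma\in-L^{\times2}$, and we apply Proposition \ref{prop:second}(1) and Lemma \ref{lem:means}.

\smallskip
\emph{Case 3: $g_u$ is irreducible, $\Delta_1(Q)\ne0$ and $\Delta_2(Q)=0$.} By Proposition \ref{prop:second}(1), it suffices to show that there are $O(T^{11/6+\varepsilon})$ pairs $(Q,u)$. Suppose that $H(Q)\in[H,2H)$. By \eqref{eq:disc}, $\Res_Q=a\ell^2$, where $\ell$ is a primitive linear form over $R$ with $H(\ell)\asymp H^{3/2}\ll T$.

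The smooth conic $\Delta_2=0$ has $O(H)$ rational points of height less than $2H$. Since $-a$ is a square and $\Res_Q$ is cubic in $Q$, each point determines $Q$ up to a square. By \eqref{eq:box}, there are $O(H\cdot(T^{2/3}/H)^{1/2})$ forms $Q$.

Fix $Q$. By Lemma \ref{lem:local}(2), $v(\ell(u))$ is even for all $v\notin S$ not dividing $\Delta_1(Q)$. So $\ell(u)$ lies in one of $O(T^\varepsilon)$ square classes. By \eqref{eq:box}, it takes $O((TH(\ell))^{1/2})$ values in each class, and each value is taken by $O(T/H(\ell))$ vectors $u$. The total is $O(T^{11/6+\varepsilon}H^{-1/4})$, which we sum over dyadic $H$.

\smallskip
\emph{Case 4: $g_u$ is reducible.} Then $[u]$ lies in the image of $\mathbb P^1(F)$ under the degree three map $(-g_2:g_1)$. This image has $O(B^{2/3})$ points of height at most $B$. The vector $u$ is determined by $[u]$ and the ideal $\mathfrak a\subset R$ generated by its coordinates, and $H(u)\Nm\mathfrak a<2T$. So there are $\ll\sum_{\Nm\mathfrak a<2T}(T/\Nm\mathfrak a)^{2/3}\ll T$ vectors $u$.

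Fix $u$, and let $v\notin S$ with $v\nmid D(u)$. If $v$ is close, the $\gamma_i$ are units. If not, they are integral and their differences are units, so at most one is a non-unit. By \eqref{eq:e}, they all have even valuation. Now $L=F\times F'$ with $F'/F$ quadratic \'etale, and genus theory gives $\#\Cl(F')[2]\ll T^\varepsilon$. So $\gamma$ lies in one of $O(T^{2\varepsilon})$ square classes. Proposition \ref{prop:second}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{eq:Y} and Proposition \ref{prop:dyadic}, the number of generic pairs is
\[\ll\sum_{\fm}4^{\omega(\fm)}\sum_{\substack{T\text{ dyadic}\\T\ll X^{1/2}/\Nm\fm}}\Big(\frac{X^{1/2}}{T\Nm\fm}\Big)^{3/2}T^2\ll X\sum_\fm\frac{4^{\omega(\fm)}}{\Nm\fm^2}\ll X.\]

The zero classes contribute $O(X)$. Any other non-generic class comes from the twist of one of at most four submodules of $E[3]$ of order $3$. Let such a submodule be the quadratic character of $d_0$. A preimage of the class is unramified outside $S$, and restriction to $F'=F(\sqrt{d_0d})$ is injective. By class field theory, there are $O(\#\Cl(F')[3])$ such preimages. Datskovsky and Wright \cite{DW} proved that the sum of $\#\Cl(F')[3]$, over the quadratic extensions $F'/F$ with discriminant of norm at most $X$, is $O(X)$. So the non-generic classes also contribute $O(X)$.
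\end{proof}

\section{Application to the full Mordell--Weil rank}\label{sec:full}

We first state the result of Koymans and Smith that we need. Let $\mathcal M$ be a finite $\mathbb F_3[G_\Q]$-module, unramified outside a finite set of places $S_0$ containing $3$ and $\infty$. Let $\mathcal X$ be a set with a height function $h$, such that each $\mathcal X_H=\{x:h(x)\le H\}$ is finite. For $x\in\mathcal X$ and $p\notin S_0$, let $\cL_{x,p}$ be a subgroup of $H^1(\Q_p,\mathcal M)$ or the symbol $\emptyset$. Assume that $h(x)$ is at least the product of the primes in $S_0$ and the primes with $\cL_{x,p}\ne H^1_{\ur}$.

Let $\Sel_x$ be the resulting Selmer group, with no condition at $S_0$ or where $\cL_{x,p}=\emptyset$. Reading $\cL_{x,v}$ as $0$ at those places, put
\[\mathcal T_x=\max_{\mathcal M'\subset\mathcal M}\ \prod_v\frac{\#\{c\in H^1(\Q_v,\mathcal M'):c\text{ maps into }\cL_{x,v}\}}{\#H^0(\Q_v,\mathcal M')},\]
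where $\mathcal M'$ runs over the $G_\Q$-submodules.

Let $\bar G_p$ be the Galois group of $\Q_p^{\ur}(\sqrt[3]p)/\Q_p$. All of $H^1(\Q_p,\mathcal M)$ is inflated from it. Two pairs $(p,\cL)$ and $(p',\cL')$ are \emph{weakly equivalent} if there are an isomorphism $\bar G_p\simeq\bar G_{p'}$ and an element of $G_\Q$ intertwining the two actions on $\mathcal M$, which together identify $\cL$ with $\cL'$.

\begin{theorem}[{\cite[Def.\ 2.6 and Thm.\ 2.7]{KS}}]\label{thm:KS}
Suppose that there are $c>0$ and densities $\mu_p$ with the following properties.
\begin{enumerate}
\item For any set of primes outside $S_0$ with product at most $H^c$, the proportion of $x\in\mathcal X_H$ with prescribed $\cL_{x,p}=\cL_p$ at these primes is within $H^{-c}$ of $\prod\mu_p(\cL_p)$. Also $\sum_p\mu_p(\emptyset)<\infty$.
\item $\mu_p(\cL)\ll1/p$ for $\cL\ne H^1_{\ur}$.
\item For each weak equivalence class, the sum of $\mu_p(\cL)$ over its members with $p\le H$ is either bounded, or at least $c\log\log H-1$ for all $H>10$.
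\end{enumerate}
Then the average of $\#\Sel_x/\mathcal T_x$ over $\mathcal X_H$ is bounded.
\end{theorem}

\begin{proposition}\label{prop:odd}
Suppose that $E[3]$ is irreducible, and let $q>1$ be a power of $3$. The average of $\rk B_{d,q}(F)$ over the non-zero $d\in\OO$ with $\|d\|\le Z$ is bounded as $Z\to\infty$.
\end{proposition}

\begin{proof}
Let $\fl=(1-\zeta_q)$ and $B^{(i)}=\fl^iI_{d,q}\otimes E$. The inclusions of lattices give isogenies $\phi_i\colon B^{(i+1)}\to B^{(i)}$. The kernel $M_i$ of $\phi_i$ is $E[3]$ or $E_{-3}[3]$, according to the parity of $i$, and does not depend on $d$. The composite of $\varphi(q)$ consecutive $\phi_i$ is multiplication by $3$. So it suffices to bound the average of $\dim\Sel(\phi_i)$ for each $i$.

Put $\mathcal M=\mathrm{Ind}_F^\Q M_i$, and let $S_0$ contain the places below $S$ and those ramified in $F$. Let $\mathcal X=\OO\setminus\{0\}$, and let $h(d)$ be a large constant times $\|d\|^k$. If $p^2\mid\Nm d$, put $\cL_{d,p}=\emptyset$. Otherwise, let $\cL_{d,p}$ be the sum of the Kummer images of $\phi_i$ at the primes above $p$, using Shapiro's lemma. Then $\Sel(\phi_i)\subset\Sel_d$.

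The condition $\cL_{d,p}$ depends only on $d$ modulo $p^2$, and it is unramified if $p\nmid\Nm d$. Counting lattice points gives hypotheses (1) and (2), with $\mu_p(\emptyset)\ll p^{-2}$.

Suppose that $p$ exactly divides $\Nm d$, and let $\fp$ be the prime above $p$ dividing $d$. It has degree one. Inertia at $\fp$ acts on $B^{(i)}[3^\infty]$ through all of $\mu_q$, so $B^{(i)}(F_\fp)[3^\infty]=H^0(F_\fp,M_{i-1})$. The Kummer image $\cL_\fp$ is therefore the image of the connecting map for
\[0\to M_i\to(\fl^{i-1}I_{d,q}/\fl^{i+1}I_{d,q})\otimes E[3]\to M_{i-1}\to0.\]
Let $K$ be the Galois closure of $F(\zeta_q,E[3])$ over $\Q$. An element of $G_F$ acts on this sequence through its actions on $K$ and on $\sqrt[3]d$. Identify $\bar G_p$ with $\mu_3\rtimes\widehat\Z$, using the lift of Frobenius that fixes $\sqrt[3]d$. We see that the weak equivalence class of $(p,\cL_{d,p})$ depends only on the Frobenius class of $\fp$ in $\Gal(K/F)$. Each $\fp$ of degree one occurs in this way with density $\gg1/p$. Likewise, the class of $(p,H^1_{\ur})$ depends only on the Frobenius class of $p$. So hypothesis (3) follows from Chebotarev's theorem, after decreasing $c$.

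It remains to bound $\mathcal T_d$. Let $\mathcal M'\ne0$ be a submodule. The factor at $p\notin S_0$ is $1$ if $p\nmid\Nm d$, and every factor is at most $\#\mathcal M$. Let $p$ and $\fp$ be as above. The natural map $\mathcal M'\to M_i$ of $G_F$-modules is non-zero, hence onto.

A class in $H^1(\Q_p,\mathcal M')$ mapping into $\cL_{d,p}$ has an image in $\cL_\fp$. If this image is zero, then the class is unramified in $\mathcal M$, hence in $\mathcal M'$. It then lies in the kernel of the surjection $H^1_{\ur}(\Q_p,\mathcal M')\to H^1_{\ur}(F_\fp,M_i)$. Since $\#H^1_{\ur}=\#H^0$, the factor at $p$ is at most
\[\frac{\#\cL_\fp}{\#H^0(F_\fp,M_i)}\le\frac{\#H^0(F_\fp,M_{i-1})}{\#H^0(F_\fp,M_i)}=1.\]
The last equality holds because $M_{i-1}$ is the linear dual of $M_i$, by the Weil pairing, and both are unramified at $\fp$.

Hence $\log\mathcal T_d\ll1+\#\{p:p^2\mid\Nm d\}$, which has bounded average. Since $\log\#\Sel_d\le\#\Sel_d/\mathcal T_d+\log\mathcal T_d$, the result follows from Theorem \ref{thm:KS}.
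\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
We bound each term of the sum in \eqref{eq:ranks}. The term $N=1$ is constant, and the terms with $N$ even are covered by Proposition \ref{prop:reduce}. There are $\gg X$ classes of order $2n$ and height less than $X$. By the finiteness of the class group and the unit theorem, each has a representative $d\in\OO$ with $\|d\|^k\ll_nX$. So Proposition \ref{prop:odd} covers the terms with $N>1$ odd.
\end{proof}

\begin{thebibliography}{BKLS}

\bibitem[AD]{AD} M. Artebani and I. Dolgachev, \emph{The Hesse pencil of plane cubic curves}, Enseign. Math. 55 (2009).

\bibitem[Bh]{Bh} M. Bhargava, \emph{Higher composition laws II: On cubic analogues of Gauss composition}, Ann. of Math. 159 (2004).

\bibitem[BKLS]{BKLS} M. Bhargava, Z. Klagsbrun, R. J. Lemke Oliver and A. Shnidman, \emph{$3$-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. 168 (2019).

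\bibitem[Ch]{Ch} S. Chan, \emph{The average number of integral points on the congruent number curves}, Adv. Math. 457 (2024).

\bibitem[CKPS]{CKPS} S. Chan, P. Koymans, C. Pagano and E. Sofos, \emph{Averages of multiplicative functions along equidistributed sequences}, arXiv:2402.08710.

\bibitem[DW]{DW} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988).

\bibitem[Er]{Er} P. Erd\H os, \emph{On the sum $\sum_{k=1}^x d(f(k))$}, J. London Math. Soc. 27 (1952).

\bibitem[Fi]{Fi} T. Fisher, \emph{The Hessian of a genus one curve}, Proc. London Math. Soc. 104 (2012).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on cubic surfaces}, Acta Arith. 79 (1997).

\bibitem[KS]{KS} P. Koymans and A. Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, arXiv:2606.31649.

\bibitem[Ma]{Ma} B. Mazur, \emph{Visualizing elements of order three in the Shafarevich--Tate group}, Asian J. Math. 3 (1999).

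\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Diophantine stability}, with an appendix by M. Larsen, Amer. J. Math. 140 (2018).

\bibitem[MRS]{MRS} B. Mazur, K. Rubin and A. Silverberg, \emph{Twisting commutative algebraic groups}, J. Algebra 314 (2007).

\bibitem[NT]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).

\bibitem[Sh]{Sh} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).

\bibitem[SW1]{SW1} A. Shnidman and A. Weiss, \emph{Rank growth of elliptic curves over $N$-th root extensions}, Trans. Amer. Math. Soc. Ser. B 10 (2023); arXiv:2112.12864.

\bibitem[SW2]{SW2} A. Shnidman and A. Weiss, \emph{Ranks of abelian varieties in cyclotomic twist families}, Algebra Number Theory 19 (2025).

\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

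\end{thebibliography}

\end{document}
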